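\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\n}{\nabla}
\newcommand{\de}{\partial}
\newcommand{\se}{\mathsf{e}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Chaotic singularities of the nonlocal mean curvature flow]{Chaotic singularities of the nonlocal mean curvature flow of convex bodies}
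\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth convex bodies which shrink to a point, at the type I rate, under the fractional mean curvature flow. We prove that, in high dimension and for small order, their rescaled shapes can reproduce any finite dimensional dynamical system with any given accuracy. Moreover, with dimension and order fixed, they can follow every prescribed path. In particular, there are singularities none of whose tangent flows moves by similarities, and the flow has no monotonicity formula of Huisken's or Perelman's type. The proof reduces the flow to an ordinary differential equation for the facets of a polytope, and shows that these equations approximate all networks of Kuramoto oscillators.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the singularities of sets $E(t)\subset\R^N$ which move by fractional mean curvature, that is,
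\begin{equation}\label{flow}
\de_tX\cdot\nu(X)=-H^\al_{E(t)}(X)\qquad\text{for }X\in\de E(t).
\end{equation}
Here $\nu$ is the outer unit normal, $\al\in(0,1)$, and
\[
H^\al_E(x):=P.V.\int_{\R^N}\frac{\one_{E^c}(z)-\one_E(z)}{|z-x|^{N+\al}}\,dz .
\]
The flow was introduced by Caffarelli and Souganidis \cite{CS}, and Imbert \cite{Imb} constructed its level set solutions. Short time existence of classical solutions is due to Julin and La Manna \cite{JL1} for bounded sets, and to Attiogbe, Fall and Weth \cite{AFW} for entire graphs. Convexity is preserved \cite{CNR}, and nonconvex sets may develop neckpinches \cite{CSV1}.

It is natural to ask next what a solution looks like when it ceases to exist. For the classical mean curvature flow, convex bodies become round \cite{H1}. In general, Huisken's monotonicity formula \cite{H2} shows that every tangent flow is a homothetically shrinking soliton, and smooth compact tangent flows are unique \cite{Sch}. Whether \eqref{flow} has such a formula is stated as an open problem by Cesaroni and Novaga \cite{CN2}, who point to it as the main obstacle to a classification of singularities. The same authors found radial self-shrinkers with several boundary components \cite{CN1}. In \cite{CN3}, the work closest to ours, they proved that the shrinking sphere is unstable for small $\al$, and that nonround convex self-shrinkers bifurcate from it. These results are compatible with the classical picture, in which a singularity settles down to a soliton. We show that this picture can fail completely, already for convex bodies.

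We need some terminology. Put $T:=\frac{\al}{(1+\al)|S^{N-1}|}$. Given a solution of \eqref{flow} on $[0,T)$, we define the \emph{rescaled solution}
\begin{equation}\label{resc}
\widetilde E(\tau):=e^{\tau}E(t),\qquad t=T\big(1-e^{-(1+\al)\tau}\big),\quad\tau\ge0 .
\end{equation}
By a \emph{type I solution} we mean a smooth solution, consisting of convex bodies, such that the sets $\widetilde E(\tau)$ stay between two fixed balls centered at the origin and have uniformly bounded principal curvatures for $\tau\ge1$. Such a solution shrinks to the origin at time $T$. Its \emph{tangent flows} are the limits of $\widetilde E(\tau_k+\cdot)$ along sequences $\tau_k\to\infty$. We call a solution a \emph{soliton} if all its time slices are similar to each other, so that rotations are allowed as well as dilations. Finally, a \emph{shape function} is a map from the convex bodies of $\R^N$ to $\R^d$ which is continuous for the Hausdorff distance and invariant under all similarities.

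Our main result says that the shape of a shrinking body can follow any itinerary.

\begin{theorem}\label{th:paths}
Let $d\in\N$ and $\e>0$. There exist $N\in\N$, a shape function $\Theta$ with values in $\R^d$, and $\mu,\al_0>0$ with the following property. For every $\al\in(0,\al_0)$ and every $1$-Lipschitz path $\gamma:[0,\infty)\to[0,1]^d$, there is a type I solution of \eqref{flow} in $\R^N$ such that
\[
\big|\Theta(\widetilde E(\tau))-\gamma(\varsigma(\mu\al\tau))\big|\le\e\qquad\text{for all }\tau\ge0,
\]
where $\varsigma$ is a $C^1$ function with $\varsigma(0)=0$ and $|\varsigma'-1|\le\e$.
\end{theorem}

We stress that $N$, $\al$ and $\Theta$ do not depend on $\gamma$. Thus, for one fixed equation, the shape can alternate between two disjoint similarity invariant classes of bodies in any prescribed order. The second result shows that any differential equation can be built into the formation of the singularity.

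\begin{theorem}\label{th:fields}
Let $X$ be a continuous vector field on the closed unit ball of $\R^d$ which points strictly inwards on the boundary, and let $\e>0$. There exist $N\in\N$, a shape function $\Theta$ and $\mu,\al_0>0$ with the following property. For every $\al\in(0,\al_0)$ and every $x^0$ in the ball, there are a type I solution of \eqref{flow} in $\R^N$ and a $C^1$ curve $x$ in the ball such that $x(0)=x^0$ and
\[
|x'-X(x)|\le\e,\qquad\big|\Theta(\widetilde E(\tau))-x(\mu\al\tau)\big|\le\e\qquad\text{for all times.}
\]
\end{theorem}

In both theorems the rescaled bodies stay close to explicit polytopes, on which $\Theta$ records certain angles between facets.

As a consequence, the question of \cite{CN2} has a negative answer. This remains so if the equality case is allowed to contain all solitons, as in Perelman's no-breather theorem \cite{Per}.

\begin{corollary}\label{cor:mono}
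There exist $N\in\N$ and $\al_0>0$ such that the following holds for $\al\in(0,\al_0)$.
\begin{enumerate}
\item[(i)] There is a type I solution of \eqref{flow} in $\R^N$ none of whose tangent flows is a soliton.
\item[(ii)] Let $\mathcal M$ be a real function on smooth convex bodies which is continuous for $C^{1,\beta}$ convergence, for some $\beta<1$, and monotone along rescaled solutions. Then $\mathcal M$ is constant along a smooth rescaled solution, defined for all $\tau\in\R$, which is not a soliton.
\end{enumerate}
\end{corollary}

Our dimensions are very large and $\al_0$ is very small. We prove nothing for low dimensions or for $\al$ close to $1$, and we do not claim that the solutions are stable.

The proof has three parts. As $\al\to0$, the flow becomes, after a change of time, the motion with constant normal speed, see \cite{CDNP}. Under this motion every polytope circumscribed about the unit ball shrinks homothetically. We first show that, for small $\al>0$, suitable solutions stay close to such polytopes for all time, while the normals of the facets turn according to an explicit ordinary differential equation. The main point is that facets do not split, which follows from a maximum principle for the slope. Next, we construct polytopes for which this equation is close to
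\begin{equation}\label{kur}
\theta_j'=\sum_{k=1}^LB_{jk}\sin(\theta_k-\theta_j),\qquad j=1,\dots,L,
\end{equation}
a network of Kuramoto oscillators \cite{Kur}, with an \emph{arbitrary} real matrix $B$. For symmetric $B$ this is a gradient system, so it is essential that nonsymmetric matrices occur. This will come down to the fact that $\pi^2\ne12$. Finally, the networks \eqref{kur} simulate every vector field.

The last step adapts the approximation of dynamical systems by recurrent networks \cite{FN} and Branicky's simulation of maps by flows \cite{Bra}. The realization of arbitrary dynamics in other evolution equations, see e.g.\ Pol\'a\v cik \cite{Pol} and Tao \cite{Tao}, was a model for the statements. Note that in \eqref{flow} there is no coefficient to choose, apart from $N$ and $\al$.

Section \ref{s:prelim} collects the notation and the regularity estimates for convex solutions. Section \ref{s:track} contains the reduction to polytopes, and Section \ref{s:network} the construction leading to \eqref{kur}. The main results are proved in Section \ref{s:proofs}.

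\section{Notation and preliminary estimates}\label{s:prelim}

We put $\gamma_N:=2/|S^{N-1}|$ and use the normalized curvature $\cH=\cH^\al_E:=\frac{\al}{|S^{N-1}|}H^\al_E$. Let $E$ be a smooth convex body, $x\in\de E$, and let $\Pi$ be the supporting half-space at $x$. Then
\begin{equation}\label{Hform}
\cH(x)=\gamma_N\al\int_{\Pi\setminus E}\frac{dz}{|z-x|^{N+\al}}
=\fint_{\{\omega\cdot\nu(x)<0\}}l(x,\omega)^{-\al}\,d\omega
=\gamma_N\int_{\de E}\frac{(z-x)\cdot\nu(z)}{|z-x|^{N+\al}}\,d\sigma(z),
\end{equation}
where $l(x,\omega)$ is the length of the chord issuing from $x$ in the direction $\omega\in S^{N-1}$. In particular, if a ball of radius $\varrho$ touches $\de E$ at $x$ from inside, then $\cH(x)\le(1+O(\al))\varrho^{-\al}$.

The rescaled solution \eqref{resc} moves with normal velocity
\begin{equation}\label{rflow}
V=x\cdot\nu-\cH .
\end{equation}
From now on we only work with \eqref{rflow}, and we drop the tilde.

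\subsection{Known facts}
A bounded set with $C^{1,1}$ boundary has a unique classical evolution, which is smooth for positive times. The existence time is bounded below on families of convex bodies which lie between two fixed balls and have uniformly bounded principal curvatures \cite{JL1}. The evolution satisfies the comparison principle \cite{Imb,SV} and preserves convexity \cite{CNR}. By comparison with dilated solutions, a convex solution depends continuously, in the Hausdorff distance, on its initial body.

Under a normal variation with speed $f$, the derivative of $\cH$ is $-\cL f-\mathsf c^2f$, where
\[
\cL f(x):=\gamma_N\al\,P.V.\!\int_{\de E}\frac{f(z)-f(x)}{|z-x|^{N+\al}}\,d\sigma(z),\qquad
\mathsf c^2(x):=\frac{\gamma_N\al}2\int_{\de E}\frac{|\nu(z)-\nu(x)|^2}{|z-x|^{N+\al}}\,d\sigma(z),
\]
see \cite{FFMMM,SV}. Applying this to translations, we get, for $v$ tangent at $x$,
\begin{equation}\label{dH}
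\de_v\cH(x)=\gamma_N\al\,P.V.\int_{\de E}\frac{v\cdot\nu(z)}{|z-x|^{N+\al}}\,d\sigma(z).
\end{equation}
Applying it to the flow and to dilations, we get, for $p:=x\cdot\nu$,
\begin{equation}\label{evol}
D_\tau\cH=\cL\cH+\mathsf c^2\cH-\al\cH,\qquad D_\tau p=\cL p+\mathsf c^2p+p-(1+\al)\cH,
\end{equation}
where $D_\tau$ is the derivative along the trajectories $x'=x-\cH\nu$ of \eqref{rflow}.

\subsection{Estimates for convex solutions}

\begin{lemma}\label{lem:L1}
Let $\al\le\frac14$ and let $E$ be a smooth convex body with $B_{1/2}\subset E\subset B_R$. Then $\int_{\de E}|\cH-1|\,d\sigma\le C(N,R)\al$.
\end{lemma}

\begin{proof}
By \eqref{Hform} and Jensen's inequality, $(2R)^{-\al}\le\cH^\al_E\le(\cH^{1/2}_E)^{2\al}\le1+2\al\cH_E^{1/2}$. The first variation of the fractional perimeter of order $\frac12$ under dilations gives
\[
\int_{\de E}H^{1/2}_E\,x\cdot\nu\,d\sigma=\big(N-\tfrac12\big)\int_E\int_{E^c}\frac{dz\,dx}{|z-x|^{N+1/2}}\le C\int_E\dist(x,\de E)^{-1/2}dx\le C .
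\]
Since $x\cdot\nu\ge\frac12$, the lemma follows.
\end{proof}

The first estimate of the next lemma uses Tso's method \cite{Tso}, which was adapted to nonlocal flows in \cite{CSV2}. We need it uniformly in $\al$. The second one is a nonlinear maximum principle in the spirit of \cite{CV}; see \cite{JL2}, on the volume preserving flow, for another approach.

\begin{lemma}\label{lem:reg}
Let $R\ge1$ and let $\al$ be small, depending on $N$ and $R$. Let $E(\tau)$ be a smooth convex solution of \eqref{rflow} with $B_{1/2}\subset E(\tau)\subset B_R$ for $0\le\tau<\tau_1$, and with $\cH\le2$ at $\tau=0$. Then $\cH\le32R$, and for every $\tau_0>0$ the principal curvatures are bounded on $[\tau_0,\tau_1)$ in terms of $N,R,\al,\tau_0$. In particular, if $\tau_1<\infty$, the solution extends smoothly beyond $\tau_1$.
\end{lemma}

\begin{proof}
We split the last integral in \eqref{Hform} at $|z-x|=\al^2$. The outer part is at most $\al^{-2\al}$. In the inner part, convexity gives $(z-x)\cdot\nu(z)\le|z-x||\nu(z)-\nu(x)|$, and we use the Cauchy--Schwarz inequality. Thus
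\[
\cH\le\al^{-2\al}+C\al^{1/2-\al}\mathsf c\le\tfrac32+\tfrac12\mathsf c ,
\]
so that $\mathsf c\ge\cH$ wherever $\cH\ge3$. Let $Q:=\cH/(p-\frac14)$. At a spatial maximum of $Q$ we have $\cL\cH\le Q\cL p$. If $Q>32$ there, then $\cH\ge3$, and \eqref{evol} yields
\[
D_\tau Q\le-\frac{\mathsf c^2Q}{4(p-\frac14)}+2Q^2\le-\frac{Q^3}{16}+2Q^2<0 .
\]
Hence $Q\le32$ and $\cH\le32R$.

In the rest of the proof constants may depend on $\al$. By \cite[Proposition 2.3]{JL2}, convex bodies between two fixed balls with bounded $\cH$ are uniformly of class $C^{1,\al}$. Let $M(\tau)$ be the largest principal curvature, attained at a point $x_0$ in a direction $e$. On a ball of fixed radius in the tangent plane at $x_0$, we write the boundary as the graph of a convex function $u$, measured inwards, and we put $W:=\sqrt{1+|\n u|^2}$. Then
\[
|\n u(y)|\le C\min\{M|y|,|y|^\al\},\qquad u_{ee}\le MW(1+u_e^2),\qquad u_{ee}(0)=M,\qquad\n u_{ee}(0)=0 .
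\]
Differentiating $u_\tau=W(\cH-x\cdot\nu)$ twice at $y=0$, we get $M'=\de_{ee}\cH+\cH M^2-M$ for a.e.\ $\tau$. With a radial cut-off function $\chi$, we have
\[
\cH=\gamma_N\al\,P.V.\int_{\R^{N-1}}\chi(z)\,\Gamma\Big(\frac{u(y+z)-u(y)}{|z|}\Big)\frac{dz}{|z|^{N-1+\al}}+\Phi(y,u(y)),
\]
where $\Gamma(t):=\int_0^t(1+t_1^2)^{-\frac{N+\al}2}dt_1$ and $\Phi$ is bounded in $C^2$. Since $u\ge0$ and $\Gamma''\le0$ on $[0,\infty)$, it follows that
\[
\de_{ee}\cH(0)\le C(1+M)+CM\int\chi\,\frac{|\n u|^2}{|z|^{N+\al}}\,dz-c\int\chi\,\frac{(M-u_{ee})_+}{|z|^{N+\al}}\,dz .
\]
Let $M$ be large, and define $r$ by $Mr^{1-\al}=\Lambda$, where $\Lambda$ is a large constant. The first integral is at most $C(M^2r^{1-\al}+r^{\al-1})\le CM$. By the divergence theorem, $\fint_{|z|<r}u_{ee}\le Cr^{\al-1}\le M/2$, so the second integral is at least $cMr^{-1-\al}$. Therefore $M'\le CM^2-cM^{2/(1-\al)}$ whenever $M$ is large. Since $2/(1-\al)>2$, the curvature bound follows.
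\end{proof}

We note that, for a type I solution, every sequence $E(\tau_k+\cdot)$ with $\tau_k\to\infty$ has a subsequence which converges in $C^{1,\beta}$, for all $\beta<1$ and locally uniformly in time. The time slices of the limit are uniformly $C^{1,1}$. By continuous dependence and \cite{JL1}, the limit is a smooth solution of \eqref{rflow} for all $\tau\in\R$.

\section{Circumscribed polytopes and the motion of their facets}\label{s:track}

In this section $\R^N=\C^{N/2}$, and $J$ denotes multiplication by $\sqrt{-1}$. Let $G$ be a finite group of unitary maps, and let $a_1,\dots,a_L$ be unit vectors. We call $(G,a_1,\dots,a_L)$ an \emph{admissible family} if the following two conditions hold.
\begin{enumerate}
\item[(A1)] The vectors fixed by the stabilizer of $a_j$ in $G$ form the complex line $\C a_j$.
\item[(A2)] For every $\vt\in\R^L$, the orbits $Ge^{\vt_jJ}a_j$ are pairwise disjoint, and their union $S(\vt)$ is not contained in a closed hemisphere.
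\end{enumerate}
Then
\[
P(\vt):=\{x\in\R^N:x\cdot a\le1\text{ for all }a\in S(\vt)\}
\]
is a polytope circumscribed about the unit ball, and each $a\in S(\vt)$ lies in the relative interior of the facet with normal $a$. For $a=e^{\vt_jJ}a_j$ we define
\begin{equation}\label{Fdef}
F_j(\vt):=\gamma_N\int_{\de P(\vt)}\frac{Ja\cdot\nu(z)}{|z-a|^N}\,d\sigma(z).
\end{equation}
The facet containing $a$ does not contribute. By (A1), if $Ja$ is replaced by any $e\perp a$ in the integrand, the result is $F_j(\vt)\,e\cdot Ja$.

We shall need a second formula for $F_j$. Put
\begin{equation}\label{Tdef}
\mathsf T(\omega):=\max_{b\in S(\vt)\setminus\{a\}}\frac{\omega\cdot b}{1-a\cdot b}.
\end{equation}
If $\omega\cdot a<0$, the ray from $a$ in the direction $\omega$ leaves $P(\vt)$ through a facet $b$ which realizes this maximum. On that facet the element of solid angle is $(1-a\cdot b)|z-a|^{-N}d\sigma$. Hence, if $Z$ is a standard Gaussian vector in $\R^N$, an integration by parts gives
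\begin{equation}\label{Fgauss}
F_j(\vt)=2\,\EE\big[\one_{\{Z\cdot a<0\}}\,\de_{Ja}\mathsf T(Z)\big]=2\,\EE\big[\one_{\{Z\cdot a<0\}}\,(Z\cdot Ja)\,\mathsf T(Z)\big].
\end{equation}
In particular, $F=(F_1,\dots,F_L)$ is a periodic Lipschitz vector field on $\R^L$.

\begin{theorem}\label{th:track}
Fix an admissible family and $\eta>0$. There is $\al_0>0$ such that the following holds for $\al\in(0,\al_0)$ and every continuous path $\vt^0:[0,1]\to\R^L$. There exist a compact connected metric space $\cC$, a continuous surjection $\xi:\cC\to[0,1]$ and, for each $c\in\cC$, a rescaled type I solution $E_c$ and a $C^1$ curve $\vt_c:[0,\infty)\to\R^L$, such that $(c,\tau)\mapsto\vt_c(\tau)$ is continuous, $\vt_c(0)=\vt^0(\xi(c))$, and
\[
\max_j|\vt_{c,j}'-\al F_j(\vt_c)|\le\al\eta,\qquad(1-\eta)P(\vt_c)\subset E_c\subset(1+\eta)P(\vt_c)\qquad\text{for all }\tau\ge0 .
\]
\end{theorem}

\begin{proof}
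Choose $R,\rho>0$ such that, for all $\vt$, we have $P(\vt)\subset B_{R/2}$ and the facet with normal $a$ contains the disc of radius $5\rho$ about $a$. We put
\[
\delta:=\frac1{|\log\al|},\qquad r:=C_1\delta,\qquad\psi(y):=\frac{9\delta}{\rho^3}(|y|-r)_+^2,\qquad c_0:=\gamma_N4^{-N}|B_1'|\le1 ,
\]
where $B'_t$ denotes a ball of dimension $N-1$ centered at the origin. The large constant $C_1$ will be fixed below, depending only on the family, and we may assume that $\eta C_1^2\le\frac18$. Constants $C,c$ depend only on the family, and not on $C_1$. The symbol $o(1)$ refers to $\al\to0$ and is uniform in the initial data and in time. Note that $\al=o(\delta^k)$ for every $k$.

If $E$ is convex and $(1-\delta)P(\vt)\subset E\subset(1+\delta)P(\vt)$, then near $a_j$ the boundary of $e^{-\vt_jJ}E$ is the graph
\[
x=y+(1-u_j(y))a_j,\qquad y\in B'_{4\rho}\subset a_j^\perp,
\]
of a convex function with $|u_j|\le\delta$. Hence $|\n u_j|\le2\delta/\rho$ on $B'_{3\rho}$.

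For $(\xi,h)\in[0,1]\times[-1,1]^L$, let $g$ be the gauge function of the polytope obtained from $P(\vt^0(\xi))$ by placing the facets of the $j$-th orbit at distance $1-\delta^2h_j$ from the origin. Let $g_\delta$ be its convolution with a radial mollifier at scale $\delta^2$, and let $E(0):=\{g_\delta\le1\}$. This is a smooth $G$-invariant convex body with curvatures at most $C\delta^{-2}$. Thus $\cH\le2$ on its boundary, and $u_j\equiv\delta^2h_j$ on $B'_{3\rho}$. Let $E(\tau)$ be the solution of \eqref{rflow} starting from $E(0)$. It is $G$-invariant. We define $\vt(\tau)$ by $\vt(0)=\vt^0(\xi)$ and
\begin{equation}\label{feedback}
\vt_j'=\al\Big(F_j(\vt)+\frac{c_0}r\fint_{B'_r}\n u_j\cdot Ja_j\,dy\Big).
\end{equation}
By the divergence theorem, the right hand side is Lipschitz in $\vt$ and continuous in $E$. So $\vt$ depends continuously on $(\xi,h)$.

Writing $P=P(\vt(\tau))$ and $\bar u_j:=\fint_{B'_r}u_j$, we let $\tau_*\in[0,\infty]$ be the supremum of the times up to which the solution exists and, for all $j$ and all unit vectors $e\perp a_j$,
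\begin{gather}
\de_eu_j\le\eta r+\psi\quad\text{in }\overline{B'_{2\rho}},\label{b1}\\
(1-\delta)P+\overline{B_{\delta^2}}\subset E\subset(1+\delta)P,\label{b2}\\
|\bar u_j|\le\delta^2 .\label{b3}
\end{gather}
Up to time $\tau_*$, Lemma \ref{lem:reg} applies, and we have
\begin{equation}\label{conseq}
\cH\le32R,\qquad|\vt_j'-\al F_j(\vt)|\le\al\eta,\qquad|\n u_j|\le\eta r\ \text{ and }\ |u_j|\le2\delta^2\ \text{ in }B'_r .
\end{equation}
At $\tau=0$, \eqref{b1} and \eqref{b2} are strict. We show in Steps 1 and 2 that they remain strict up to time $\tau_*$. We write $u=u_j$, $a=a_j$ and $W=\sqrt{1+|\n u|^2}$. In the frame rotating with $\vt_j$, equation \eqref{rflow} reads
\begin{equation}\label{ueq}
u_\tau=W\cH-1+u-y\cdot\n u+\vt_j'\,Jx\cdot(a+\n u).
\end{equation}

\emph{Step 1: the slope.} Let $w:=\de_eu$. By (A1), $\fint_{B'_r}\n u$ is a multiple of $Ja$. Moreover $\de_ex=e-wa$, and $J\de_ex\cdot(a+\n u)=-e\cdot Ja+O(\delta)$. We differentiate \eqref{ueq} and use \eqref{dH} and \eqref{feedback}. For $|y|\le\rho$ this gives
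\begin{equation}\label{weq}
w_\tau=\gamma_N\al W\,\mathcal I-b\cdot\n w+\al\mathcal R-\frac{c_0\al}r\fint_{B'_r}w .
\end{equation}
Here $|b-y|\le C\delta$ by \eqref{conseq}, and, with $\Sigma$ the graph over $B'_{2\rho}$,
\begin{gather*}
\mathcal I(y):=P.V.\int_{B'_{2\rho}}(w(y')-w(y))\,k(y,y')\,dy',\qquad k(y,y'):=|x(y)-x(y')|^{-N-\al},\\
\mathcal R(y):=\gamma_NW\int_{\de E\setminus\Sigma}\frac{\de_ex\cdot\nu(z)}{|z-x|^{N+\al}}\,d\sigma(z)-F_j(\vt)\,e\cdot Ja+O(\delta).
\end{gather*}
Clearly $|\mathcal R|\le C$. When convex bodies converge, the measures $\nu\,d\sigma$ converge weakly, together with their total masses. Hence \eqref{b2}, \eqref{Fdef} and a compactness argument show that $\mathcal R=o(1)$ in $B'_{2r}$.

Suppose that equality occurs in \eqref{b1} for a first time, at a point $y$. Then $|y|<\rho$, since $\psi>2\delta/\rho$ outside $B'_\rho$. At this point, $w_\tau\ge0$, $\n w=\n\psi$, and
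\[
\mathcal I=-\mathcal D+P.V.\int_{B'_{2\rho}}(\psi(y')-\psi(y))k\,dy',\qquad\mathcal D:=\int_{B'_{2\rho}}(\eta r+\psi-w)(y')\,k\,dy'\ge0 .
\]
Since $|\n u|\le C\delta$, we have, for $|z|<\rho$,
\[
|k(y,y+z)-k(y,y-z)|\le C\delta\,\frac{u(y+z)+u(y-z)-2u(y)}{|z|^{N+1+\al}} .
\]
By convexity and the first formula in \eqref{Hform}, it follows that
\[
\Big|P.V.\int_{B'_\rho}z\,k(y,y+z)\,dz\Big|\le\frac{C\delta\,\cH}{\al}\le\frac{C\delta}\al .
\]
Together with $|D^2\psi|\le C\delta$, this gives $\al\mathcal I\le-\al\mathcal D+C\al\delta+C\delta|\n\psi(y)|$. Next, $b\cdot\n\psi\ge(|y|-C\delta)|\n\psi|$, and $\n\psi$ vanishes unless $|y|>C_1\delta$. If $C_1$ is large, we therefore deduce from \eqref{weq} that
\begin{equation}\label{key}
\tfrac12|y||\n\psi(y)|+\gamma_N\al\mathcal D+\frac{c_0\al}r\fint_{B'_r}w\le\al\mathcal R(y)+C\al\delta .
\end{equation}
In particular $|y||\n\psi(y)|\le C\al=o(\delta^3)$, which forces $|y|<2r$. Thus $\mathcal R(y)=o(1)$, and $k(y,y')\ge(4r)^{-N}$ for $y'\in B'_r$. Consequently
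\[
\gamma_N\mathcal D\ge\frac{c_0}r\fint_{B'_r}(\eta r-w),
\]
and \eqref{key} yields $c_0\eta\le o(1)$. This is impossible for small $\al$.

\emph{Step 2: the inclusions.} We take $C_1\ge24R$. By \eqref{conseq}, the supporting plane at $y=0$ shows that $x\cdot a\le1+2\delta^2+R\eta r<1+\delta$ on $e^{-\vt_jJ}E$. Hence the second inclusion in \eqref{b2} is strict.

Suppose that the first one ceases to be strict at a first time. Then a ball of radius $\delta^2$, centered in $(1-\delta)P$, touches $\de E$ from inside at a point $x$ with normal $\nu$, and
\begin{equation}\label{contact}
x\cdot\nu=(1-\delta)h_P(\nu)+\delta^2,\qquad\text{where }h_P(\nu):=\max_{z\in P}z\cdot\nu .
\end{equation}
As $P$ moves with speed $O(\al)$, we have $V(x)\le C\al$. Moreover $\cH(x)\le(1+O(\al))\delta^{-2\al}$. Hence $x\cdot\nu\le1+\delta^3$ and $h_P(\nu)\le1+2\delta$. The vector $\nu/h_P(\nu)$ lies in the polar body of $P$, so it is a convex combination $\sum t_aa$ of points of $S(\vt)$. Since
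\[
1-\Big|\sum t_aa\Big|^2=\frac12\sum_{a,a'}t_at_{a'}|a-a'|^2\ge c\,\big(1-\max_at_a\big),
\]
we get $|\nu-a|\le C_2\delta$ for some $a\in S(\vt)$, with $C_2$ depending only on the family. We take $C_1\ge2C_2$. Let $\nu'$ be the component of $\nu$ orthogonal to $a$. Using the points of the graph over $B'_r$ and \eqref{conseq}, we find
\[
1+\delta^3\ge x\cdot\nu\ge r|\nu'|+(1-|\nu'|^2)(1-2\delta^2).
\]
As $|\nu'|\le r/2$, this implies $|\nu'|\le6\delta/C_1$ and $x\cdot\nu\ge1-C\delta^2$. On the other hand, $h_P(\nu)\le1+R|\nu'|\le1+\delta/4$, so \eqref{contact} gives $x\cdot\nu\le1-\delta/2$. This is a contradiction.

\emph{Step 3: the heights.} We average \eqref{ueq} over $B'_r$. By \eqref{conseq} and Lemma \ref{lem:L1},
\[
|\bar u_j'-\bar u_j|\le2\eta r^2+C\al r^{1-N}\le\tfrac12\delta^2 .
\]
So, if $\tau_*<\infty$, then $|\bar u_j(\tau_*)|=\delta^2$ for some $j$, and this level is crossed outwards with positive speed. It follows that $\tau_*$ is a continuous function of $(\xi,h)$ with values in $[0,\infty]$, and that $\tau_*=0$ when $h\in\de[-1,1]^L$.

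\emph{Step 4: the choice of the initial heights.} We use a parametrized form of Wa\.zewski's argument. For $m\in\N$, the map
\[
(\xi,h)\mapsto\delta^{-2}\big(\bar u_j(\min\{\tau_*,m\})\big)_{j=1,\dots,L}
\]
is continuous, and it equals $h$ when $h\in\de[-1,1]^L$. By the continuation principle for the Brouwer degree, see \cite{Bro}, its zero set contains a compact connected set $\cC_m$ which meets both $\{\xi=0\}$ and $\{\xi=1\}$. On $\cC_m$ we have $\tau_*>m$. A subsequence of $(\cC_m)$ converges in the Hausdorff distance to a compact connected set $\cC$, which also meets both ends and on which $\tau_*=\infty$. The theorem follows from \eqref{b2}, \eqref{conseq} and Lemma \ref{lem:reg}.
\end{proof}

\section{Polytopes which move as networks of oscillators}\label{s:network}

This section is devoted to the proof of the following result.

\begin{proposition}\label{prop:kur}
Let $B$ be a real $L\times L$ matrix, $L\ge2$, and let $\e>0$. There exist an admissible family with $L$ orbits and numbers $s,\mu>0$ with the following properties.
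\begin{enumerate}
\item[(i)] For all $\theta\in\R^L$ and all $j$,
\[
\Big|\frac{F_j(s\theta)}{\mu s}-\sum_{k=1}^LB_{jk}\sin(\theta_k-\theta_j)\Big|\le\e .
\]
\item[(ii)] If $P(s\theta)$ and $P(s\theta')$ are similar, and both $\theta_j-\theta_k$ and $\theta'_j-\theta'_k$ lie in $[0,\frac\pi2]$, then $\theta_j-\theta_k=\theta'_j-\theta'_k$.
\end{enumerate}
\end{proposition}

\subsection{Periodic patterns}
For $r\in\{\pm1,\pm3\}$ we put
\[
Y(r):=\{y\in\pi\Z^3:\cos y_1+\cos y_2+\cos y_3=r\},\qquad
\Psi(r):=-\fint_{[0,\pi]^3}\dist(y,Y(r))^2\cos y_1\,dy .
\]
Since $Y(-r)=Y(r)+(\pi,\pi,\pi)$, the function $\Psi$ is odd. On $[0,\pi]^3$ we have $\dist(y,Y(3))^2=|y|^2$ and $\dist(y,Y(1))^2=|y|^2+\pi^2-2\pi\max_ly_l$. Integrating by parts in $y_1$, we find
\begin{equation}\label{Psi}
\Psi(3)=2,\qquad\Psi(1)=2-\frac2{\pi^2}\int_0^\pi t^2\sin t\,dt=\frac8{\pi^2}.
\end{equation}
The point is that $\Psi$ is not linear.

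\begin{lemma}\label{lem:blocks}
There exist $m\in\N$, $\lambda>0$ and numbers $r_{jb}\in\{\pm1,\pm3\}$, for $1\le j\le L$ and $1\le b\le m$, such that the matrix $\widehat B_{jk}:=\sum_br_{jb}\Psi(r_{kb})$ satisfies $|\lambda\widehat B_{jk}-B_{jk}|\le\e/(2L)$ for $j\ne k$, and such that the integers $n_j:=\#\{b:|r_{jb}|=1\}$ are pairwise distinct.
\end{lemma}

\begin{proof}
Fix $j\ne k$ and a pair $(r_j,r_k)$. Take the $2^{L-2}$ columns with these two entries and with all other entries equal to $\pm3$ in all possible ways. Since $\Psi$ is odd, these columns contribute to no off-diagonal entry of $\widehat B$ except $\widehat B_{jk}$ and $\widehat B_{kj}$. For $(r_j,r_k)=(3,\pm1)$ and $(1,\pm3)$, the contribution to this pair of entries is $2^{L-2}$ times
\[
\pm\big(24/\pi^2,\,2\big)\qquad\text{and}\qquad\pm\big(2,\,24/\pi^2\big),
\]
respectively. These two vectors are linearly independent, because $\pi^2\ne12$. Repeating such sets of columns and taking $\lambda$ small, we can therefore approximate all off-diagonal entries of $B$. Finally, the $2^L$ columns with $|r_j|=1$ and $|r_k|=3$ for all $k\neq j$ do not change the off-diagonal entries, and they increase $n_j$ only. Adding such sets, we make the $n_j$ distinct.
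\end{proof}

Put $D:=3m$ and write $y=(y_0,\dots,y_D)\in\R^{1+D}$. For $\theta\in\R^L$ and $1\le j\le L$ we define the $2\pi$-periodic sets
\[
\Gamma_j:=(\theta_j+2\pi\Z)\times Y(r_{j1})\times\dots\times Y(r_{jm}),\qquad\Gamma_{j+L}:=\Gamma_j+(\pi,\dots,\pi).
\]

\subsection{The polytopes}
Let $U:=\C\otimes(\R^2)^{\otimes D}$ and
\[
\se(y):=e^{y_0J}\,(\cos y_1,\sin y_1)\otimes\dots\otimes(\cos y_D,\sin y_D),\qquad\se(y)\cdot\se(y')=\prod_{l=0}^D\cos(y_l-y'_l).
\]
The image $\mathbb T$ of $\se$ is a flat torus in the unit sphere of $U$, and the vectors $\se,\de_0\se,\dots,\de_D\se$ are orthonormal.

We use two parameters: a small number $\ell>0$ and a large prime $q\equiv1\pmod{4L}$. Let $g$ be a generator of $\mathbb F_q^*$. We call the elements of $\mathbb F_q$ \emph{vertices}. A pair $\{v,v'\}$ of distinct vertices has \emph{color} $k\in\{1,\dots,2L\}$ if $v-v'=g^n$ with $n\equiv k\pmod{2L}$. This does not depend on the order of $v$ and $v'$, since $-1$ is a $2L$-th power. With $X$ a standard normal variable, we define $A$ and $s$ by
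\[
2q\,\PP(X>A)=1,\qquad s:=\frac1{2\lfloor A/(2\ell)\rfloor}.
\]
Thus $A\to\infty$ and $sA\to\ell$ as $q\to\infty$. Since $\pi/s\in2\pi\Z$, the sets $\Sigma_k:=\se(s\Gamma_k)$ are finite and symmetric, and they span $U$.

We take $\R^N:=U\otimes\R^{\mathbb F_q}$, denote the basis of the second factor by $\one_v$, and put
\[
S:=\Big\{\tfrac1{\sqrt2}\,\se\otimes(\one_v\pm\one_{v'}):\ \{v,v'\}\text{ has color }k,\ \ \se\in\Sigma_k,\ \ 1\le k\le2L\Big\}.
\]
Let $G$ be the finite unitary group generated by the following maps.
\begin{itemize}
\item The maps of $U$ which act on $\se(sy)$ by the translation $y_0\mapsto y_0+2\pi$, by a reflection $y_l\mapsto2\pi n-y_l$ with $l\ge1$ and $n\in\Z$, or by a permutation within one of the $m$ triples of coordinates.
\item The changes of sign of the vectors $\one_v$, and the permutations $v\mapsto g^{2Ln}v+v_0$.
\item The translation by $(\pi,\dots,\pi)$ in $y$, combined with the permutation $v\mapsto g^Lv$.
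\end{itemize}
Then $S$ consists of $L$ orbits, the $j$-th one being formed by the colors $j$ and $j+L$. A change of $\theta_j$ rotates this orbit, so that $S=S(s\theta)$ in the notation of Section \ref{s:track}.

The stabilizer of $a=\frac1{\sqrt2}\se\otimes(\one_p+\one_{p'})\in S$ contains the changes of sign at all other vertices and the map $v\mapsto p+p'-v$. For each $l\ge1$, it also contains the reflection of the $l$-th factor $\R^2$ which fixes $\se$. Hence (A1) holds. Condition (A2) holds since different orbits use different pairs of vertices, and $S$ is symmetric and spans $\R^N$.

\subsection{The limit of the vector field}
Let $\zeta=(\zeta_0,\dots,\zeta_D)$ be a standard Gaussian vector, and put
\[
f_k(y):=e^{-\ell^2\dist(y,\Gamma_k)^2},\qquad\mathcal W(y):=\frac1{2L}\sum_{k=1}^{2L}\EE\,f_k\Big(y+\frac{\zeta}{\sqrt2\,\ell}\Big).
\]

\begin{lemma}\label{lem:limit}
Let $\ell$ be fixed and $y_*\in\Gamma_j$. Then, as $q\to\infty$ and uniformly in $\theta$,
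\[
A\,F_j(s\theta)\longrightarrow\Phi_j(\theta):=\tfrac12\,\EE\big[\zeta_0\log\mathcal W(y_*+\zeta/\ell)\big].
\]
\end{lemma}

\begin{proof}
By periodicity, it suffices to argue along convergent sequences of parameters $\theta$. We use \eqref{Fgauss} with $a=\frac1{\sqrt2}\se_*\otimes(\one_p+\one_{p'})$, where $\se_*=\se(sy_*)$ and $\{p,p'\}$ has color $j$. We write $Z=\sum_vZ_v\otimes\one_v$, with independent standard Gaussian vectors $Z_v\in U$, and we put
\[
z_v:=Z_v\cdot\se_*,\qquad\zeta^v:=\big(Z_v\cdot(\de_l\se)(sy_*)\big)_{l=0,\dots,D}.
\]
Then $\sqrt2\,Z\cdot a=z_p+z_{p'}$ and $\sqrt2\,Z\cdot Ja=\zeta^p_0+\zeta^{p'}_0$. We split the maximum \eqref{Tdef} as
\[
\mathsf T=\max\{\mathsf T_{pp'},\mathsf T_p,\mathsf T_{p'},\mathsf T_\emptyset\},
\]
according to which of the vertices $p,p'$ are used by $b$. In the last three terms $a\cdot b\le\frac12$. We define $\mathsf T^0_p,\mathsf T^0_{p'},\mathsf T^0_\emptyset$ by replacing all the sets $\Sigma_k$ by $\mathbb T$, and we put $\mathsf T^0:=\max\{\mathsf T_{pp'},\mathsf T^0_p,\mathsf T^0_{p'},\mathsf T^0_\emptyset\}$.

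\emph{Step 1.} The isometry of $U$ induced by $y_0\mapsto2\theta_j-y_0$ preserves $\se_*$, $\Sigma_j$ and $\mathbb T$, and it reverses $J\se_*$. Applying it to all $Z_v$, we see that $\mathsf T^0$ gives zero in \eqref{Fgauss}. Hence
\begin{equation}\label{Fdiff}
A\,F_j=\sqrt2\,\EE\big[\one_{\{z_p+z_{p'}<0\}}\,(\zeta^p_0+\zeta_0^{p'})\,A(\mathsf T-\mathsf T^0)\big].
\end{equation}
The sets $\Sigma_k$ are $Cs$-dense in $\mathbb T$, and we maximize functions on $\mathbb T$ whose second derivatives are at most $C\max_v|Z_v|$. Therefore
\begin{equation}\label{UI}
0\le A(\mathsf T^0-\mathsf T)\le Cs^2A\max_v|Z_v|\le\frac CA\max_v|Z_v|,
\end{equation}
and the same holds for each of the three partial maxima. The right hand side is bounded in $L^2$. This justifies the passages to the limit below.

\emph{Step 2.} We fix $Z_p$ and $Z_{p'}$, and determine the limit law of $\mathsf T_p$. Let $x\in\R$, $t:=A+z_p+x/A$ and $Y:=Z_p+t\se_*$, and let $h_k$ be the support function of $\Sigma_k$. For $b=\frac1{\sqrt2}\se\otimes(\one_p\pm\one_v)$, the quotient in \eqref{Tdef} exceeds $\sqrt2\,t$ if and only if $(Y\pm Z_v)\cdot\se>2t$. So we have to estimate the probability of the event $h_k(Y+w)>2t$, where $w=Z_v=X\se_*+w^\perp$ and $k$ is the color of $\{p,v\}$.

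On this event $|Y+w|>2t$, and the parallelogram identity gives
\[
|w|^2\ge2t^2-|Y|^2+\tfrac12|w-Y|^2\ge A^2-C+\tfrac12|w-Y|^2 .
\]
Hence the part of the event where $|w-Y|>A^{1/4}$ has probability $o(\PP(X>A))$. In particular, the overlap of the events for the two signs is negligible. On the remaining part, $X>0$ and $X^2\ge A^2-C-\frac23|w^\perp|^2$. So its conditional probability, given $w^\perp$, is at most $Ce^{|w^\perp|^2/3}\,\PP(X>A)$, which is an integrable bound.

For fixed $w^\perp$ and $X=A+O(1/A)$, a Taylor expansion of $\se$ at $sy_*$ gives
\[
h_k(Y+w)=t+z_p+X+\frac{m_k(\zeta^p+\zeta^v)+o(1)}A,
\]
where
\[
m_k(\omega):=\max_{y\in\Gamma_k-y_*}\big(\ell\,\omega\cdot y-\ell^2|y|^2\big)=\frac{|\omega|^2}4-\ell^2\dist\Big(y_*+\frac\omega{2\ell},\Gamma_k\Big)^2 .
\]
Moreover $h_k(Y+w)$ is increasing in $X$ for $|w-Y|\le A^{1/4}$, and $\PP(X>A+x'/A)/\PP(X>A)\to e^{-x'}$ for every $x'$. By dominated convergence, and completing the square,
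\[
\frac{\PP(h_k(Y+w)>2t)}{\PP(X>A)}\to e^{-x}\,\EE\,e^{m_k(\zeta^p+\zeta)}=e^{-x}\,2^{\frac{D+1}2}e^{|\zeta^p|^2/2}\,\EE\,f_k\Big(y_*+\frac{\zeta^p}\ell+\frac\zeta{\sqrt2\,\ell}\Big).
\]
For each color there are $q/(2L)+O(1)$ vertices $v$, and the $Z_v$ are independent. Consequently
\begin{equation}\label{gumbel}
\PP\Big(A\big(\tfrac1{\sqrt2}\mathsf T_p-A-z_p\big)\le x\Big)\to\exp\Big(-2^{\frac{D+1}2}e^{|\zeta^p|^2/2}\,\mathcal W(y_*+\zeta^p/\ell)\,e^{-x}\Big).
\end{equation}
The same holds for $\mathsf T^0_p$, with $\mathcal W$ replaced by $1$. The two limit laws are integrable and differ by the translation $\log\mathcal W(y_*+\zeta^p/\ell)$. Passing to subsequences along which the pair converges in law, and using \eqref{UI}, we obtain
\begin{equation}\label{meandiff}
\EE\big[A(\mathsf T_p-\mathsf T^0_p)\,\big|\,Z_p,Z_{p'}\big]\to\sqrt2\,\log\mathcal W(y_*+\zeta^p/\ell).
\end{equation}

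\emph{Step 3.} We still fix $Z_p$ and $Z_{p'}$, now with $z_p+z_{p'}<0$. Then $\mathsf T_{pp'}$ is bounded independently of $q$. Indeed, if $w\cdot\se_*<0$, then $w\cdot\se/(1-\se_*\cdot\se)\le|w|^2/(2|w\cdot\se_*|)$ for all unit vectors $\se\ne\se_*$. By \eqref{gumbel},
\[
\mathsf T_p=\sqrt2(A+z_p)+o(1),\qquad\mathsf T_{p'}=\sqrt2(A+z_{p'})+o(1)
\]
in probability. The number $\max_v|Z_v|$ and the two largest values of $|z_v|$ are all $A+o(1)$ in probability, so $\mathsf T^0_\emptyset=\sqrt2A+o(1)$. By \eqref{UI}, each of these three statements holds both with and without the superscript $0$.

If $z_p,z_{p'}<0$, it follows that $\mathsf T-\mathsf T^0=\mathsf T_\emptyset-\mathsf T^0_\emptyset$ with probability tending to $1$. This quantity is independent of $Z_p$ and $Z_{p'}$, so this event contributes $o(1)$ to \eqref{Fdiff}. The event $\{z_p>0,\ z_p+z_{p'}<0\}$ has probability $\frac18$, and on it $\mathsf T-\mathsf T^0=\mathsf T_p-\mathsf T^0_p$ with probability tending to $1$. By \eqref{meandiff}, its contribution to \eqref{Fdiff} tends to $\frac14\EE[\zeta_0\log\mathcal W(y_*+\zeta/\ell)]$. The event with $p$ and $p'$ exchanged contributes the same amount.
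\end{proof}

\begin{lemma}\label{lem:fourier}
As $\ell\to0$, uniformly in $\theta$,
\[
\Phi_j(\theta)=\frac{4\ell^3}L\,e^{-\frac3{2\ell^2}}\Big(\sum_{k=1}^L\widehat B_{jk}\sin(\theta_k-\theta_j)+O(\ell^2)\Big).
\]
\end{lemma}

\begin{proof}
The function $f:=\frac1{2L}\sum_kf_k$ is invariant under the translation by $(\pi,\dots,\pi)$. So only frequencies $n\in\Z^{1+D}$ with $|n|^2$ even occur in its Fourier series. The passage from $f$ to $\mathcal W$ multiplies the $n$-th coefficient by $e^{-|n|^2/(4\ell^2)}$. Let $\bar f=1+O(\ell^2)$ be the mean of $f$, and let $Q$ be the part of $f$ with $|n|^2=2$. Then
\[
\log\mathcal W=\log\bar f+e^{-\frac1{2\ell^2}}\,Q/\bar f+O\big(e^{-1/\ell^2}\big),
\]
and the remainder has the same invariance. The operator $\phi\mapsto\EE[\zeta_0\,\phi(\cdot+\zeta/\ell)]$ has the multiplier $\sqrt{-1}\,n_0\ell^{-1}e^{-|n|^2/(2\ell^2)}$. Hence
\[
\Phi_j=\frac1{2\ell}\,e^{-\frac3{2\ell^2}}\Big(\de_0Q(y_*)/\bar f+O\big(e^{-\frac1{2\ell^2}}\big)\Big).
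\]
For $k\le L$, the function $f_k$ is the product of the even function $e^{-\ell^2\dist(t,2\pi\Z)^2}$ of $t=y_0-\theta_k$ and of $m$ functions, one for each triple, which are even in each variable. Each factor has mean $1+O(\ell^2)$. The mean of the first factor times $\cos t$ is $2\ell^2+O(\ell^4)$. For $l$ in the $b$-th triple, the mean of the corresponding factor times $\cos y_l$ is $\ell^2\Psi(r_{kb})+O(\ell^4)$. As $f_{k+L}$ has the same coefficients as $f_k$ for $|n|^2=2$, the part of $Q$ which depends on $y_0$ is
\[
\frac{8\ell^4}L\sum_{k=1}^L\cos(y_0-\theta_k)\sum_{b=1}^m\big(\Psi(r_{kb})+O(\ell^2)\big)\sum_{l\text{ in triple }b}\cos y_l .
\]
At $y_*$ we have $y_0\in\theta_j+2\pi\Z$, and the innermost sum equals $r_{jb}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kur}]
The diagonal entries of $B$ and $\widehat B$ play no role. Thus (i) follows from Lemmas \ref{lem:blocks}, \ref{lem:limit} and \ref{lem:fourier}, if we first choose $\ell$ small and then $q$ large.

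For (ii), we join two normals $a,b\in S$ by an edge if $a\cdot b>\frac12$. This requires that they use the same pair of vertices with the same relative sign. Hence, for large $q$, each connected component of this graph is a copy of some $\Sigma_k$. In the $j$-th orbit, its cardinality is $3^{n_j}$ times a number independent of $j$. As the $n_j$ are distinct, a similarity between two of our polytopes preserves each orbit of normals. For $j\ne k$, it therefore preserves the largest scalar product between a normal of the $j$-th orbit and one of the $k$-th orbit. If $t=\theta_j-\theta_k\in[0,\frac\pi2]$, this number is
\[
\tfrac12\max\big\{\cos(st)\cos(s\pi)^n,\ \cos(s(\pi-t))\cos(s\pi)^{n'}\big\},
\]
with integers $n,n'\ge0$ which do not depend on $\theta$. On the whole interval, the maximum is the first expression if $n\le n'$ and the second one if $n>n'$. Both are strictly monotone in $t$, which proves (ii).
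\end{proof}

\section{Proof of the main results}\label{s:proofs}

Both theorems follow from the next statement.

\begin{proposition}\label{prop:real}
Let $K\subset\R^d$ be a closed cube, let $X:K\to\R^d$ be continuous, and let $\e>0$. There exist $N$, a shape function $\Theta$ and $\mu,\al_0>0$ such that the following holds for $\al\in(0,\al_0)$ and every continuous path $x^0:[0,1]\to K$. There are a compact connected metric space $\cC$, a continuous surjection $\xi:\cC\to[0,1]$, rescaled type I solutions $E_c$ and $C^1$ curves $x_c:[0,\infty)\to\R^d$, depending continuously on $c\in\cC$, such that $x_c(0)=x^0(\xi(c))$ and, as long as $x_c$ remains in $K$,
\[
|x_c'-X(x_c)|\le\e,\qquad\big|\Theta(E_c(\tau))-x_c(\mu\al\tau)\big|\le\e .
\]
\end{proposition}

\begin{proof}
After a translation, we may assume that $K\subset[1,\infty)^d$. All odd Taylor coefficients of $\sin\arctan t=t(1+t^2)^{-1/2}$ are nonzero. So the closed span in $C(K)$ of the functions $\sin\arctan(w\cdot x)$, $w\in\R^d$, contains all odd powers of $w\cdot x$, and thus all odd polynomials. These are dense, since $K\cap(-K)=\emptyset$. Hence there are vectors $v_k,w_k\in\R^d$, indexed by $d<k<L$ for some $L$, such that
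\begin{equation}\label{approx}
\Big|X(x)-\sum_kv_k\sin\phi_k^*(x)\Big|\le\frac\e2\quad\text{on }K,\qquad\text{where }\phi_k^*(x):=\arctan(w_k\cdot x).
\end{equation}
For a small $\kappa>0$, we consider the following system of the form \eqref{kur}, in which $1\le j\le d<k<L$:
\begin{equation}\label{net}
\begin{aligned}
\theta_L'&=0,\qquad\qquad\theta_j'=\kappa\sum_kv_{kj}\sin(\theta_k-\theta_j),\\
\theta_k'&=\frac1\kappa\sin(\theta_L-\theta_k)+\frac1{\kappa^2}\sum_jw_{kj}\big(\sin(\theta_j-\theta_k)-\sin(\theta_L-\theta_k)\big).
\end{aligned}
\end{equation}
Let $\theta$ be a $C^1$ curve which satisfies \eqref{net} up to errors of size at most $2\kappa^2$. Put $x_j:=(\theta_j-\theta_L)/\kappa$ and $\phi_k:=\theta_k-\theta_L$. As long as $x\in K$, we have
\[
x'=\sum_kv_k\sin\phi_k+O(\kappa),\qquad
\phi_k'=\frac1\kappa\sqrt{1+(w_k\cdot x)^2}\,\sin\big(\phi_k^*(x)-\phi_k\big)+O(1).
\]
If $\phi_k=\phi_k^*(x)$ initially, it follows that $|\phi_k-\phi_k^*(x)|\le C\kappa$. By \eqref{approx}, we then have $|x'-X(x)|\le\e$, provided $\kappa$ is small. We fix such a $\kappa$, with $\kappa K\subset[0,\frac\pi2]^d$.

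We now apply Proposition \ref{prop:kur} to the matrix of \eqref{net}, with accuracy $\kappa^2$. By its part (ii), $x(\theta)$ is a well defined continuous function on the compact set of similarity classes of the polytopes $P(s\theta)$ with $x(\theta)\in K$. The similarity classes of convex bodies form a metric space, so Tietze's theorem extends this function to a shape function $\Theta$. By compactness, there is $\eta\in(0,\mu s\kappa^2)$ such that
\[
|\Theta(E)-x(\theta)|\le\e\qquad\text{if }x(\theta)\in K\text{ and }(1-\eta)P(s\theta)\subset E\subset(1+\eta)P(s\theta).
\]
Finally, we apply Theorem \ref{th:track} with this $\eta$ and the path $\vt^0=s\theta^0$, where $\theta^0_L=0$, $\theta^0_j=\kappa x^0_j$ and $\theta^0_k=\phi_k^*(x^0)$. The curves $\theta_c$ defined by $\vt_c(\tau)=s\theta_c(\mu\al\tau)$ satisfy \eqref{net} up to errors at most $2\kappa^2$. Hence $x_c:=x(\theta_c)$ has the required properties.
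\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fields}]
We extend $X$ continuously to a cube containing the ball in its interior. We may assume that $\e<-X(x)\cdot x$ for $|x|=1$, so that curves with $|x'-X(x)|\le\e$ cannot leave the ball. It then suffices to apply Proposition \ref{prop:real} with a constant path $x^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:paths}]
We may assume that $\e<\frac12$, and it suffices to obtain the estimate with $8\e$ in place of $\e$. Let $p_1,\dots,p_m\in[0,1]^d$ be an $\e$-dense set of points, and let $I_1,\dots,I_m\subset(\frac14,\frac34)$ be disjoint nondegenerate closed intervals. We choose continuous functions $f:\R\to[0,1]$ and $g:\R\to[0,1]^d$ such that, for every $k$, we have $f=0$ near the left endpoint of $I_k$, $f=1$ near its right endpoint, and $g=p_k$ near $I_k$.

For $(\omega,z,w,x)\in\R^2\times\R\times\R\times\R^d$, we consider the system
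\begin{equation}\label{clock}
\begin{gathered}
\omega'=(1-|\omega|)\omega+\frac{2\pi}\e\,(-\omega_2,\omega_1),\\
w'=\Lambda(\omega_2)_+\big(f(z)-w\big),\qquad x'=\Lambda(\omega_2)_+\big(g(z)-x\big),\qquad z'=\Lambda(\omega_2)_-\,(w-z).
\end{gathered}
\end{equation}
Consider a curve which satisfies \eqref{clock} up to errors of size $\e'$, with $\omega(0)=(1,0)$. Then $|\omega|$ stays close to $1$, and the argument of $\omega$ equals $2\pi\varsigma/\e$, where $\varsigma(0)=0$ and $\varsigma'=1+O(\e')$. Let $t_n$ be the time at which $\varsigma=n\e$.

During the first half of the period $[t_n,t_{n+1}]$, $z$ is almost constant, while $w$ and $x$ relax to $f(z)$ and $g(z)$. During the second half, $w$ and $x$ are almost constant, while $z$ relaxes to $w$. We choose $\Lambda$ large and then $\e'\le\e$ small. By Gronwall's inequality, the following then holds. If $z(t_n)\in I_k$, and $w(t_n)$ and the components of $x(t_n)$ lie in $[-1,2]$, then:
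\begin{enumerate}
\item[(a)] the curve stays in $K:=[-3,3]^{d+4}$ on $[t_n,t_{n+1}]$, and $w(t_{n+1})\in[-1,2]$;
\item[(b)] $|x-p_k|\le|x(t_n)-p_k|+\e$ on $[t_n,t_{n+1}]$, and $|x(t_{n+1})-p_k|\le\e$;
\item[(c)] $z(t_{n+1})<\frac14$ if $z(t_n)$ is the left endpoint of $I_k$, and $z(t_{n+1})>\frac34$ if it is the right endpoint.
\end{enumerate}
We apply Proposition \ref{prop:real} to \eqref{clock} on $K$ with accuracy $\e'$, and we let $\Theta$ be the $x$-component of the resulting shape function. Nothing so far depends on $\gamma$.

Given $\gamma$, we choose $k_n$ with $|p_{k_n}-\gamma(n\e)|\le\e$ for $n\ge0$. We take a path of initial points along which $\omega=(1,0)$, $w=0$, $x=p_{k_0}$, and $z$ runs through $I_{k_0}$. Let $\cC_0$ be the space given by Proposition \ref{prop:real}. We claim that there are compact connected sets $\cC_0\supset\cC_1\supset\cdots$ such that $c\mapsto z(t_n)$ maps $\cC_n$ onto $I_{k_n}$.

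Indeed, assume that $\cC_0,\dots,\cC_n$ have been found. By induction, (a)--(c) apply on $\cC_n$ to the periods $0,\dots,n$. The function $c\mapsto z(t_{n+1})$ is continuous on $\cC_n$, and by (c) it takes values on both sides of $I_{k_{n+1}}$. Since $\cC_n$ is compact and connected, some component of the preimage of $I_{k_{n+1}}$ is mapped onto $I_{k_{n+1}}$. We call it $\cC_{n+1}$, which proves the claim.

Let $c\in\bigcap_n\cC_n$. Since $|p_{k_n}-p_{k_{n-1}}|\le3\e$, property (b) gives $|x-p_{k_n}|\le5\e$ on $[t_n,t_{n+1}]$. Hence $|x-\gamma\circ\varsigma|\le7\e$ for all times, and $E_c$ is the required solution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mono}]
We apply Theorem \ref{th:paths} with $d=1$, $\e=\frac14$ and $\gamma(t)=\dist(t,2\Z)$. On every interval of length $3/(\mu\al)$, the function $\Theta(E(\tau))$ takes a value at most $\frac14$ and a value at least $\frac34$. By continuity, the same is true for every tangent flow. Since $\Theta$ is invariant under similarities, no tangent flow is a soliton. This is (i).

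For (ii), the monotone function $\mathcal M(E(\tau))$ has a limit in $[-\infty,\infty]$ as $\tau\to\infty$. Let $E_\infty$ be a tangent flow. By the remark after Lemma \ref{lem:reg}, it is a smooth rescaled solution, and each of its time slices is a $C^{1,\beta}$ limit of sets $E(\tau)$ with $\tau\to\infty$. So $\mathcal M$ equals this limit on every time slice of $E_\infty$, which by (i) is not a soliton.
\end{proof}

\end{document}
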